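# Degree-uniform commuting projections and Stokes stability on simplicial meshes in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two stability theorems for high-order finite elements on simplicial meshes in any dimension. First, the finite element de Rham complexes admit local commuting projections that are bounded in $L^2$ uniformly in both the mesh size and the polynomial degree. Second, on every mesh the inf-sup constant of the Scott–Vogelius element is bounded below independently of the degree. The second bound is also uniform in the mesh size under a local nondegeneracy condition, for degree at least 6 in three dimensions.

## 1. Results

Degree-preserving trace liftings, such as those of Parker and Süli [PS1, PS2], are tools for proving that finite element methods are stable uniformly in the degree. We prove two basic statements of this kind. To my knowledge, the first was open in dimensions $n\ge2$ and the second in dimensions $n\ge3$.

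Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded Lipschitz polyhedral domain with a conforming simplicial mesh. *Elements* are its $n$-simplices and *facets* are its $(n-1)$-simplices. Unlabelled norms are $L^2$ norms.

### 1.1 Commuting projections

Let $\partial\Omega=\Gamma\cup\Gamma'$, where $\Gamma,\Gamma'$ are unions of facets and are topological manifolds with common boundary $\Gamma\cap\Gamma'$. Either may be empty. Let $H_\Gamma\Lambda^k$ be the closure, in the norm $\|u\|+\|du\|$, of the smooth $k$-forms vanishing near $\Gamma$.

Let $V=(V^k)$, $V^k\subset H_\Gamma\Lambda^k$, be any of the standard complexes of [AFW1]. Thus the local space of $V^k$ is $\mathcal P_{r_k}\Lambda^k$ or $\mathcal P^-_{r_k}\Lambda^k$ with $r_k\ge1$, and the local space of $V^{k+1}$ lies between $\mathcal P_{r_k-1}\Lambda^{k+1}$ and $\mathcal P^-_{r_k}\Lambda^{k+1}$. This covers the Lagrange, Nédélec, Raviart–Thomas and BDM elements.

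**Theorem A.** *There are projections $\Pi:L^2\Lambda^k(\Omega)\to V^k$ such that $d\Pi=\Pi d$ on $H_\Gamma\Lambda^k$ and*
$$\|\Pi u\|_{L^2(T)}\le C\|u\|_{L^2(\tilde\omega_T)}$$
*for every element $T$. Here $\tilde\omega_T$ is the union of the elements meeting $T$. The constant $C$ depends only on $n$ and the shape regularity of the mesh.*

The following consequences are immediate, with constants independent of mesh size and degree.

* One has both $\|u-\Pi u\|\le C\operatorname{dist}_{L^2}(u,V^k)$ and $\|d(u-\Pi u)\|\le C\operatorname{dist}_{L^2}(du,V^{k+1})$.
* If $u\in H_\Gamma\Lambda^k$ and $du\in V^{k+1}$, then some $v\in V^k$ satisfies $dv=du$ and $\|v\|\le C\|u\|$.
* For $k=0$, $\Pi$ is stable in $L^2$ and $H^1$ simultaneously. Hence interpolating the $L^2$ and $H^1$ norms on $V^0$ gives a norm equivalent to that of $[L^2,H^1_\Gamma]_\theta$.

Theorem A also supplies, uniformly in the degree, the $L^2$-bounded projections required by the improved error estimates and the eigenvalue theory of [AFW2, §3].

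**Previous results.** $L^2$-bounded commuting projections were constructed in [CW], and local ones in [AG, EGPV], without uniformity in the degree. The commuting projections designed for high degree require extra regularity [MR], or are stable up to a term involving $du$ [EGSV, CV]. A degree-uniform $H^1$-stable projection is given in [Vo]. Simultaneous $L^2$ and $H^1$ stability was obtained in [LZ] on a triangle, for lowering the degree by a bounded amount. The interpolation statement was known in two dimensions [KMR].

### 1.2 The Scott–Vogelius element

Let $U_p\subset H^1_0(\Omega)^n$ consist of the piecewise polynomial fields of degree at most $p$, and put $Q_p=\operatorname{div}U_p$. The inf-sup constant $\beta_p$ is the supremum of those $\beta$ for which every $q\in Q_p$ equals $\operatorname{div}v$ for some $v\in U_p$ with $\beta\|\nabla v\|\le\|q\|$.

Already in two dimensions, $\beta_p$ degenerates at nearly singular vertices. We measure this effect as follows. For a face $f$ of dimension $m<n$, use orthogonal coordinates $(x_f,x_\perp)$ in which $x_\perp=0$ on $f$.

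Let $\mathcal B_j(f)$ be the space of tuples $(g_T)_{T\supset f}$ of homogeneous polynomials of degree $j$ in $x_\perp$, with the $L^2$ inner product of the unit ball in each component. Let $\mathcal S_j(f)$ consist of the tuples that match on interior facets containing $f$ and vanish on boundary facets containing $f$. Consider the maps
$$\operatorname{div}:\mathcal S_{j+1}(f)^n\to\mathcal B_j(f).\tag{1}$$
Let $\Theta>0$ be the minimum of $1$ and all their **nonzero** singular values, over $m\le n-2$ and $0\le j<2^{n-2-m}$. This quantity depends only on the angles of the mesh. Exactly singular vertices and edges are allowed.

**Theorem B.**

1. *On every mesh, $\inf_{p\ge1}\beta_p>0$.*
2. *If $p\ge p_0:=\max(2n,\,2^{n-1}+1)$, then $\beta_p\ge c>0$, where $c$ depends only on $n$, $\Omega$, the shape regularity and a lower bound for $\Theta$.*

Thus $p_0=4$ for $n=2$ and $p_0=6$ for $n=3$.

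**Corollary C.** *The Scott–Vogelius element is stable uniformly in mesh size and degree on barycentric (Alfeld) refinements of shape-regular meshes for $p\ge n$, and on the Freudenthal meshes of the unit cube in $\mathbb R^3$ for $p\ge4$.*

**Previous results.** For $n=2$, Vogelius [Vg] proved a lower bound decaying algebraically in $p$. Scott and Vogelius [SV] proved uniformity in the mesh size for $p\ge4$, and Ainsworth and Parker [AP] proved uniformity in both parameters. For $n\ge3$, stability was known for fixed degree on special meshes, including Alfeld splits [GN] and Freudenthal meshes [Z, DMYZ, LL].

### 1.3 Method and scope

Theorem A combines an extension theorem for cochain maps (§3) with degree-preserving smoothing operators (§4). The decomposition in §4 is a variant of the Falk–Winther bubble transform [FW]. The new point is to factor each bubble through simplices without boundary conditions, where smoothing is elementary.

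Theorem B follows the face-by-face strategy of [Vg, Z]. The degree-uniform steps are new, and use rational cutoffs in the spirit of [MS, PS1].

The degree is the same on all elements. The projections of Theorem A come from a finite-dimensional duality argument, not a closed formula. We do not characterize $Q_p$ or claim that $p_0$ is optimal.

## 2. Notation and analytic tools

Let $x_i$ be the vertices and $\lambda_i$ the hat functions. Let $\Delta$ be the set of simplices of the mesh, including $\emptyset$. We identify a simplex with its vertex set, but "$I\subset\Gamma$" means that the whole simplex lies in $\Gamma$. Let $\omega_I$ be the union of the elements containing $I$, and put $b_I=\prod_{i\in I}\lambda_i$.

In local estimates we rescale so that $\operatorname{diam}\omega_I=1$. Constants may depend on $n$ and the shape regularity, but never on the degree.

For $\mu=(\mu_i)_{i\in I}$ put
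$$\rho=1-\sum_{i\in I}\mu_i,\qquad \Phi_I(\mu,y)=\sum_{i\in I}\mu_ix_i+\rho y .$$
When $\mu_i,\rho\ge0$, the map $\Phi_I(\mu,\cdot)$ sends every simplex containing $I$ into itself. Write $\lambda_I=(\lambda_i)_{i\in I}$ and $\rho_I=1-\sum_{i\in I}\lambda_i$.

Extend functions by zero and define
$$A_rg(x)=r^{-n}\int_{|y-x|\le2r}|g(y)|\,dy,\qquad Mg=\sup_{r>0}A_rg .$$
The maximal operator $M$ is bounded on $L^2$. If $x,y\in\omega_I$ and $0\le\mu_i\le\lambda_i(x)$ for $i\in I$, then $|\Phi_I(\mu,y)-x|\le\rho$. For such $\mu$ with $\rho>0$, therefore,
$$\int_{\omega_I}|g(\Phi_I(\mu,y))|\,dy\le A_\rho g(x).\tag{2}$$

**Lemma 1.** *On an element $T$ of diameter comparable to $1$, put $\delta=\min_{i\in T}\lambda_i$ and*
$$\mathcal Hg(x)=\int_0^2\frac{A_rg(x)}{r+\delta(x)}\,dr.$$
*Then $\|\mathcal Hg\|_{L^2(T)}\le C\|g\|$.*

*Proof.* The range $r<\delta$ contributes at most $Mg$. The rest is at most $C\int|g(y)|(\delta(x)+|x-y|)^{-n}dy$. This kernel is bounded by a sum, over the facets, of kernels $C(|x_n|+|y_n|+|x'-y'|)^{-n}$, in coordinates where the facet lies in $\{x_n=0\}$. Integrating such a kernel in $x'$ gives $C/(|x_n|+|y_n|)$. Apply Young's inequality tangentially and Hilbert's inequality in the normal variable. ∎

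On each element $T$, fix a smooth $\theta$ of integral one supported in a ball in the interior of $T$, transplanted from a reference element. The regularized Poincaré operator on $k$-forms, $k\ge1$, is
$$Pu(x)=\int_0^1\!\!\int\theta(y)(1-s)^{k-1}\,\iota_{x-y}u\big((1-s)x+sy\big)\,dy\,ds,\tag{3}$$
and $P=0$ on functions. We use the following facts from Costabel–McIntosh [CM]:

* $P:L^2(T)\to H^1(T)$ is bounded;
* $dPu+Pdu$ equals $u$ for $k\ge1$, and $u-\int\theta u$ for $k=0$;
* $P$ maps $\mathcal P_r^-\Lambda^{k+1}$ into $\mathcal P_r^-\Lambda^k$.

Let $\kappa$ be contraction with the Euler field about any point. By [AFW1],
$$\mathcal P_r^-\Lambda^k=\{u\in\mathcal P_r\Lambda^k:\kappa u\in\mathcal P_r\Lambda^{k-1}\},\tag{4}$$
and both polynomial families are preserved by affine pullbacks.

## 3. Extending cochain maps

For a cochain complex $X$ of real inner product spaces, $w\in X^k$ and $t>0$, put
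$$K_t^X(w)^2=\inf_{x\in X^{k-1}}\big(t^{-2}\|x\|^2+\|w-dx\|^2\big).$$
The next lemma is a version, for subcomplexes, of Ameur's theorem on Hilbert couples [Am]. Its proof uses trace duality and factorization, as in the interpolation theorems of Sarason and Arveson.

**Lemma 2.** *Let $X,Y$ be finite-dimensional complexes, $V\subset X$ a subcomplex, and $B:V\to Y$ a cochain map. Suppose $K_t^Y(Bw)\le C K_t^X(w)$ for all $k$, $w\in V^k$ and $t>0$. Then $B$ extends to a cochain map $X\to Y$ of norm at most $C$.*

*Proof.* Normalize so that $C=1$. Write $\operatorname{str}=\sum_k(-1)^k\operatorname{tr}_{Y^k}$, and let $\|\cdot\|_1$ be the trace norm. Let $R:Y\to V$ have degree $0$, let $Q:Y\to X$ have degree $-1$, and put $Z=R+dQ+Qd$. We claim that
$$|\operatorname{str}(BR)|\le\|Z\|_1.\tag{5}$$

Put $A=(Z^*Z)^{1/2}+\varepsilon$ with $\varepsilon>0$. Apply the Hodge and singular value decompositions to $Y$ with the inner product $(A\cdot,\cdot)$. They give an $A$-orthonormal basis of homogeneous elements $e_i,f_i,h_j$ with
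$$f_i=t_i\,de_i,\quad t_i>0,\qquad dh_j=0.$$
For a basis vector $b$, the dual functional $b^*=(Ab,\cdot)$ has norm $\|Ab\|$. Moreover $\|Zb\|\le\|Ab\|$ and $\sum_b\|Ab\|^2=\operatorname{tr}A$.

Since $f_i^*d=e_i^*/t_i$, the pair $e_i,f_i$ contributes $\pm f_i^*(Bw_i)$ to $\operatorname{str}(BR)$, where
$$w_i=t_i(dR-Rd)e_i=t_i(dZ-Zd)e_i=d(t_iZe_i)-Zf_i .$$
Note that $w_i\in V$. Put $a_i^2=\|Ae_i\|^2+\|Af_i\|^2$. The last expression gives $K^X_{t_i}(w_i)\le a_i$. Writing $f_i^*(y)=f_i^*(y-dx)+e_i^*(x)/t_i$ gives $|f_i^*(y)|\le a_iK^Y_{t_i}(y)$. So the pair contributes at most $a_i^2$ in absolute value.

Since $h_j^*d=0$, we have $|h_j^*(y)|\le\|Ah_j\|K_t^Y(y)$ for every $t$. Since $Rh_j=Zh_j-dQh_j$, we have $\lim_{t\to\infty}K_t^X(Rh_j)\le\|Ah_j\|$. So $h_j$ contributes at most $\|Ah_j\|^2$. Summing and letting $\varepsilon\to0$ proves (5).

By (5), $Z\mapsto\operatorname{str}(BR)$ is a well-defined functional of norm at most one on the space of such $Z$. By Hahn–Banach and trace duality, it equals $Z\mapsto\operatorname{str}(\Pi Z)$ for some $\Pi:X\to Y$ of degree $0$ with $\|\Pi\|\le1$. Taking $Q=0$ shows that $\Pi|_V=B$. Taking $R=0$ gives $\operatorname{str}((\Pi d-d\Pi)Q)=0$ for all $Q$, so $\Pi d=d\Pi$. ∎

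The lemma remains true if $X$ is an increasing union of finite-dimensional subcomplexes containing $V$. Indeed, $Y$ is finite-dimensional, so a diagonal subsequence of the extensions converges.

## 4. Proof of Theorem A

For $I\in\Delta$, let $\mathcal X_I$ be the complex of piecewise polynomial forms of arbitrary degree on $\omega_I$ whose traces match on interior facets containing $I$ and vanish on facets of $\Gamma$ containing $I$. Put $\mathcal X=\mathcal X_\emptyset$.

The space $\mathcal X$ is dense in $H_\Gamma\Lambda$, and hence in $L^2\Lambda$. To see this, let $u$ be smooth on $\mathbb R^n$ and vanish near $\Gamma$, and let $N$ be the number of vertices. Pull $u$ back to $[0,1]^N$ by $\mu\mapsto\sum\mu_ix_i/\sum\mu_i$, and cut it off near $\mu=0$. The tensor Bernstein approximations of its coefficients converge in $C^1$. They vanish on the coordinate faces corresponding to simplices of $\Gamma$. Their pullbacks by $(\lambda_i)_i$ therefore lie in $\mathcal X$ and converge to $u$.

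For an oriented simplex $e=(e_0,\dots,e_j)$, write
$$\phi_e(\lambda)=j!\sum_l(-1)^l\lambda_{e_l}\,d\lambda_{e_0}\wedge\cdots\widehat{d\lambda_{e_l}}\cdots\wedge d\lambda_{e_j}.$$
For any partition of unity in place of $\lambda$, the Whitney map $c\mapsto\sum_ec_e\phi_e$ is a cochain map.

### 4.1 Local functionals

Put $\tilde\lambda_i=\lambda_i^2/\sum_l\lambda_l^2$. For $F\ne\emptyset$, let $Z_F$ be the complex spanned by the forms $\phi_G(\tilde\lambda)$ with $G\supset F$ and $G\not\subset\Gamma'$. These forms are supported in $\omega_F$ and have zero trace on $\Gamma'$. Because of the squares, *all their coefficients* vanish on facets not containing $F$.

As a simplicial cochain complex, $Z_F$ is the kernel of the restriction map between the complexes that compute the local cohomologies of $\bar\Omega$ and of $\Gamma'$ at a relative interior point of $F$. The local cohomology of a manifold is $\mathbb R$ in top degree at interior points, and zero at boundary points. The long exact sequence gives:

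* if $F\subset\Gamma$, then $Z_F$ is exact;
* otherwise its only cohomology is $\mathbb R$ in degree $n$, detected by $\int_\Omega$.

For each flag $\mathbf F=(F_0\subsetneq\dots\subsetneq F_j)$ of nonempty simplices we choose $z_{\mathbf F}\in Z_{F_0}^{n-j}$, with $z_{\mathbf F}=0$ if $F_j\subset\Gamma$. For $j=0$ and $F_0\not\subset\Gamma$, we require $\int z_{\mathbf F}=1$. For $j\ge1$ we solve
$$(-1)^{n-j+1}dz_{\mathbf F}=\sum_l(-1)^lz_{\mathbf F\setminus F_l}.$$
The right side lies in $Z_{F_0}$ and is closed. It has integral zero when $j=1$ and $F_0\not\subset\Gamma$, and it vanishes when $F_j\subset\Gamma$. So the choice is possible. Only finitely many combinatorial types of $Z_F$ occur, so the coefficients of $z_{\mathbf F}$ in the spanning forms can be taken uniformly bounded.

Put $\gamma_{\mathbf F}(u)=\int z_{\mathbf F}\wedge u$ for $j$-forms $u$. Let $\gamma_{\mathbf F}$ be zero on forms of other degrees, and zero for flags with repetitions. Stokes' theorem gives
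$$\gamma_{\mathbf F}(du)=\sum_l(-1)^l\gamma_{\mathbf F\setminus F_l}(u),\qquad u\in\mathcal X_{F_0}.$$

For $I\in\Delta$ and $e=(e_0,\dots,e_j)$ with $I\cup e\in\Delta$, define
$$\beta^I_e=\sum_{\pi\in S_{j+1}}\operatorname{sgn}(\pi)\,\gamma_{(I\cup\{e_{\pi0}\},\ I\cup\{e_{\pi0},e_{\pi1}\},\ \dots,\ I\cup e)} .$$
We allow $e$ to meet $I$. Barycentric subdivision is a chain map, so
$$\beta_e^I(du)=\sum_l(-1)^l\beta^I_{e\setminus e_l}(u)\quad(u\in\mathcal X_I),\qquad\qquad \beta_e^I=0\ \text{ if } I\cup e\subset\Gamma.\tag{6}$$
For an element $T$, a subset $J\subset T$ and $\emptyset\ne e\subset T\setminus J$, we also have
$$\sum_{J\subset I\subset T}(-1)^{|I|}\beta_e^I=0.\tag{7}$$
Indeed, for fixed $\pi$, adding $e_{\pi0}$ to $I$ or removing it leaves the flag unchanged.

### 4.2 A decomposition of the identity

For $u\in\mathcal X_J$, write its pullback in both variables $(\mu,y)$ as
$$\Phi_J^*u=\sum_{\sigma\subset J}d\mu_\sigma\wedge u^J_\sigma(\mu).$$
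Each $u_\sigma^J(\mu)$ is a form in $y$. It belongs to $\mathcal X_J$, because $\Phi_J$ preserves the simplices containing $J$. For the same reason, when $J\subset I$ this construction also acts on $\mathcal X_I$.

For $J\subset I\subset T$ with $J\neq T$, define on $T$
$$U_J^Iu=\sum_{\sigma\subset J}\ \sum_{\emptyset\ne e\subset T\setminus J}\beta_e^I\big(u^J_\sigma(\lambda_J)\big)\,d\lambda_\sigma\wedge\phi_e(\lambda/\rho_J),$$
and put $U_T^Tu=u$. Define
$$B_Iu=\sum_{J\subset I}(-1)^{|I\setminus J|}U_J^Iu\quad\text{on each }T\supset I,\qquad B_Iu=0\quad\text{outside }\omega_I.$$
By (7),
$$\sum_{I\in\Delta}B_Iu=u,\qquad u\in\mathcal X.\tag{8}$$

The term $B_\emptyset u=\sum_e\beta_e^\emptyset(u)\phi_e(\lambda)$ is a cochain map into $V$, by (6). By scaling, it satisfies the local bound of Theorem A.

For $I\ne\emptyset$, let $V_I\subset\mathcal X_I$ consist of the forms whose pieces lie in the local spaces of $V$. Let $Y_I\subset V$ consist of the forms supported in $\omega_I$.

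**Proposition 3.** *For $I\neq\emptyset$, $B_I:\mathcal X_I\to\mathcal X$ is a cochain map. For each $t>0$ there are operators $S_t,H_t:\mathcal X_I\to\mathcal X$, of degrees $0$ and $-1$, that map $V_I$ into $Y_I$ and satisfy*
$$B_I=S_t+dH_t+H_td,\qquad \|S_tu\|+t\|S_tdu\|+t^{-1}\|H_tu\|+\|H_tdu\|\le C\|u\|_{L^2(\omega_I)} .$$

The statement is scale invariant. We construct the operators for $0<t\le1$, and in both cases below $S_1=0$. For $t>1$ we then take $S_t=0$ and $H_t=H_1$.

### 4.3 Proof of Proposition 3 when $I=T$ is an element

Here $\beta_e^T=\gamma_{(T)}$ for vertices $e$, and $\beta_e^T=0$ otherwise. Thus $U_J^Tu$ is the average over $y$, with density $z_{(T)}$, of the pullbacks of $u$ by the affine maps $x\mapsto\Phi_J(\lambda_J(x),y)$.

Consequently $B_T$ commutes with $d$, preserves the polynomial spaces and annihilates constants. It is $L^2$-bounded by (2). Its trace on $\{\lambda_i=0\}$ is zero, because the terms $J$ and $J\cup\{i\}$ cancel there.

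Let $s_tu$ be the average, with density $\theta(y)$, of the pullbacks of $u$ by $x\mapsto(1-t)x+ty$. Integration by parts in $y$ gives $|s_tu|+t|s_tdu|\le CMu$. Differentiation in $t$ gives $\|u-s_tu\|\le Ct\|u\|_{H^1}$. Put
$$S_t=B_Ts_t,\qquad H_t=B_T(1-s_t)P.$$
The assertions follow from the properties of $P$, which imply that $Pd$ is $L^2$-bounded.

### 4.4 Proof of Proposition 3 when $\dim I<n$

Fix a vertex $a\in I$. Let $G$ be a vertex set with $a\in G$ and $I\cup G\in\Delta$. Let $\Sigma_G$ be the abstract simplex with vertices $i\in I$ and new vertices $i'$ for $i\in G$. Denote its barycentric coordinates by $(\mu_i)_{i\in I}$ and $(\nu_i)_{i\in G}$, so that $\rho=\sum\nu_i$. On $\Sigma_G\cap\{\rho>0\}$ define
$$E_Gu=\sum_{\sigma\subset I}d\mu_\sigma\wedge\mathcal Wu^I_\sigma(\mu),\qquad \mathcal Wv=\sum_{\emptyset\ne e\subset G}\beta^I_e(v)\,\phi_e(\nu/\rho).$$
By (6), $E_G$ commutes with $d$, and $E_G=0$ if $I\cup G\subset\Gamma$.

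**Step 1: $E_G$ preserves $\mathcal P_r$ and $\mathcal P_r^-$.** Put the origin at $x_a$ and let $\xi=\sum_{i\in I\setminus a}\mu_ix_i$. Then $\Phi_I=\xi+\rho y$, and $(\xi,\nu)$ are affine coordinates on $\Sigma_G$. The space $\mathcal X_I$ is preserved by $\kappa$, by taking homogeneous parts, and by derivatives and contractions tangent to $I$.

Suppose $u$ has homogeneous coefficients of degree $r$. By Taylor's formula, its pullback under $(\xi,\zeta)\mapsto\xi+\zeta$ is a sum of terms $\alpha(\xi)\wedge v(\zeta)$. Here $v\in\mathcal X_I$ is a $j$-form with homogeneous coefficients of some degree $s$, and $\alpha$ has homogeneous coefficients of degree $r-s$. The corresponding term of $E_Gu$ is $\alpha\wedge\tilde v$, where
$$\tilde v=\rho^{s+j}\,\mathcal Wv+\rho^{s+j-1}d\rho\wedge\mathcal W\kappa v .$$
The map $v\mapsto\tilde v$ commutes with $d$. We check that $\tilde v$ is polynomial of degree $s$.

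* For $s\ge1$, this follows from $\phi_e(\nu/\rho)=\rho^{-|e|}\phi_e(\nu)$.
* For $s=0$ and $j\ge1$, we have $v=d\kappa v/j$, and the previous case applies to $\kappa v$.
* For $s=j=0$, we have $d\tilde v=0$, so $\tilde v$ is constant.

Thus $E_G$ preserves $\mathcal P_r$. The Euler field of $(\xi,\nu)$ is $\xi\cdot\partial_\xi+\rho\partial_\rho$ at fixed $\nu/\rho$. The same expression at fixed $y$ is carried by $\Phi_I$ to the Euler field of $\mathbb R^n$. So $E_G$ commutes with $\kappa$, and by (4) it preserves $\mathcal P_r^-$.

**Step 2: a pointwise bound.** Each coefficient of $E_Gu$ is a sum of boundedly many terms
$$\frac{\nu_i}{\rho}\int_T\eta(y)\,u_c(\Phi_I(\mu,y))\,dy,\qquad T\supset I.$$
Here $u_c$ is a coefficient of $u$. The function $\eta$ is bounded in $C^1(T)$ and vanishes on the facets not containing $I$. For $l\in I$,
$$\partial_{\mu_l}[u_c(\Phi_I)]=\rho^{-1}(x_l-y)\cdot\nabla_y[u_c(\Phi_I)].$$
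The field $x_l-y$ is tangent to the facets containing $I$. So integration by parts on $T$ produces no boundary terms, and
$$|E_Gu|+\rho|\nabla E_Gu|\le C\int_{\omega_I}|u(\Phi_I(\mu,y))|\,dy.\tag{9}$$

**Step 3: factorization.** For $J\subset I$ and $a\in D\subset G$, define a simplicial map $\psi_{J,D}$ from the mesh to $\Sigma_G$. It sends a vertex $i$ to $i$ if $i\in J$, to $i'$ if $i\in D\setminus J$, and to $a'$ otherwise. Put
$$\Psi_G=\sum_{J\subset I}\ \sum_{a\in D\subset G}(-1)^{|I\setminus J|+|G\setminus D|}\,\psi_{J,D}^* .$$
This cochain map sends polynomial forms to conforming piecewise polynomial forms of the same type. It annihilates constants.

The form $\Psi_Gw$ has zero trace on any simplex that misses a vertex $i\in I\cup G$. Indeed, the terms cancel in pairs on toggling $i$ in $J$ if $i\in I$, and in $D$ otherwise. So $\Psi_Gw$ is supported in $\omega_I$, and it has zero trace on $\Gamma$ when $I\cup G\not\subset\Gamma$. We claim that
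$$B_I=\sum_{G:\ I\cup G\not\subset\Gamma}\Psi_GE_G.\tag{10}$$
The omitted $G$ may be included, since $E_G=0$ for them. On $T\supset I$ only the sets $G\subset T$ contribute, and $E_Gu$ is then the trace of $E_Tu$ on $\Sigma_G$. Summing over $G$ eliminates every $D$ except $D=T$. Finally, $\psi_{J,T}^*E_Tu=U_J^Iu$ on $T$ by definition. This proves (10).

**Step 4: smoothing.** On $\Sigma_G$ let $g_s(\zeta)=(1-s)\zeta+sa'$. For a $k$-form $w$ put
$$h_tw(\zeta)=\int_0^t(1-s)^{k-1}\iota_{\zeta-a'}\,w(g_s\zeta)\,ds,$$
with $h_t=0$ on functions. Cartan's formula gives $1=g_t^*+dh_t+h_td$. By (4), $h_t$ maps $\mathcal P_r^-\Lambda^{k+1}$ into $\mathcal P_r^-\Lambda^k$. With sums as in (10), set
$$S_t=\sum_G\Psi_Gg_t^*E_G,\qquad H_t=\sum_G\Psi_Gh_tE_G .$$
Only the bounds remain to be checked.

Let $w=E_Gu$, $x\in T\supset I$ and $\zeta=\psi_{J,D}(x)$. At the point $g_s\zeta$ we have $0\le\mu_i\le\lambda_i(x)$ and $r/2\le\rho\le r$, where $r=\rho_J(x)+s$. By (2) and (9),
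$$|w(g_s\zeta)|+r\,|dw(g_s\zeta)|\le CA_ru(x).$$
Since $J\ne T$, we have $\rho_J(x)\ge\delta(x)$. Hence, at $\zeta$,
$$|g_t^*w|+t|g_t^*dw|+t^{-1}|h_tw|\le CMu(x),\qquad |h_tdw|\le C\int_{\delta(x)}^2A_ru(x)\frac{dr}r\le C\mathcal Hu(x).$$
Lemma 1 completes the proof of Proposition 3. ∎

### 4.5 Conclusion

Let $I\ne\emptyset$ and $w\in V_I$. Write $w=dx+y$ with $x,y\in\mathcal X_I$. Then
$$B_Iw=d(H_tw)+(S_tw+H_tdw),$$
and both $H_tw$ and $S_tw+H_tdw$ lie in $Y_I$. Since $dw=dy$, Proposition 3 gives
$$t^{-1}\|H_tw\|+\|S_tw+H_tdw\|\le C\big(t^{-1}\|x\|+\|y\|\big).$$
Thus $K_t^{Y_I}(B_Iw)\le CK_t^{\mathcal X_I}(w)$. By Lemma 2, $B_I|_{V_I}$ extends to a cochain map $\Pi_I:\mathcal X_I\to Y_I$ of $L^2$ norm at most $C$. Put
$$\Pi u=B_\emptyset u+\sum_{I\ne\emptyset}\Pi_I(u|_{\omega_I}).$$
This is a cochain map $\mathcal X\to V$, and by (8) it is the identity on $V$. Only the terms with $I\subset T$ contribute on $T$, which gives the local bound. Density of $\mathcal X$ completes the proof of Theorem A. ∎

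## 5. Proof of Theorem B

Let $\mathbb P_\ell$ denote the polynomials of degree at most $\ell$. A piecewise polynomial *vanishes to order $N$* on a face if, on each element containing that face, its derivatives of order less than $N$ vanish there.

### 5.1 Lifting a derivative from a face

**Lemma 4.** *Let $f\subset T$ be a face of dimension $m<n$. Let $g\in\mathbb P_\ell(T)$, $|\alpha|=j$, $r\ge1$ and $c=\partial^\alpha g|_f$. If $m\ge1$, assume that $b_f^r$ divides $c$. If $m=0$, assume that $r\le\ell-j$.*

*Then there is a polynomial $\tilde c$ in the variables $(\lambda_i)_{i\in f}$, of degree at most $\ell-j$, which is divisible by $b_f^r$, equals $c$ on $f$, and satisfies*
$$|\tilde c|+\rho_f|\nabla\tilde c|\le C_{j,r}\,\rho_f^{-j}Mg\quad\text{on }\omega_f.$$

*Proof.* Start with $a(\mu)=\int\theta(y)(\partial^\alpha g)(\Phi_f(\mu,y))\,dy$. It has degree at most $\ell-j$ and equals $c$ when $\rho=0$. Integration by parts and (2) give, for every $k$,
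$$|\nabla^ka(\mu)|\le C_k\,\rho^{-j-k}Mg(x)\qquad\text{whenever }x\in\omega_f,\ 0\le\mu\le\lambda_f(x).\tag{11}$$

For $i\in f$, put $\tau=1-\sum_{l\ne i}\mu_l$ and
$$L_ia=\sum_{k<r}\frac{\partial_i^ka|_{\mu_i=0}}{k!}\,\big(\mu_i^k-\mu_i^r\tau^{k-r}\big).$$
This vanishes when $\rho=0$, because then $\mu_i=\tau$. The bracket is homogeneous of degree $k$ in $(\mu_i,\tau)$, and $0\le\mu_i\le\tau$. Setting $\mu_i=0$ replaces $\rho$ by $\tau\ge\rho$. Hence $L_ia$ also satisfies (11).

Write $a$ as its Taylor polynomial of degree $r-1$ in $\mu_i$ plus $\mu_i^ra^\sharp$. Then
$$a-L_ia=\mu_i^r\big(a^\sharp-a^\sharp|_{\mu_i=\tau}+\tau^{-r}a|_{\mu_i=\tau}\big).$$
Here $a|_{\mu_i=\tau}$ is $c$, written in the coordinates $(\mu_l)_{l\ne i}$ of $f$. It is divisible by $\tau^r$ if $m\ge1$, while $\tau=1$ if $m=0$. So $a-L_ia$ is a polynomial of degree at most $\ell-j$ that is divisible by $\mu_i^r$. The operation $1-L_i$ also preserves divisibility by $\mu_l^r$ for $l\ne i$. Applying it successively for all $i\in f$ gives $\tilde c$. ∎

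### 5.2 Removing the jets of the pressure

**Lemma 5.** *Let $f$ be a face of dimension $m<n$, let $N\ge1$, and let $q\in Q_p$. If $m\ge1$, assume that $q$ vanishes to order $2N$ on $\partial f$. If $m=0$, assume that $p\ge2N+1$. Then there is $v_f\in U_p$, supported in $\omega_f$, such that:*

* *$q-\operatorname{div}v_f$ vanishes to order $N$ on $f$;*
* *$\operatorname{div}v_f$ vanishes to order $N$ on every other $m$-face;*
* *$v_f$ vanishes on all facets not containing $f$, and $\|\nabla v_f\|\le C\|q\|_{L^2(\omega_f)}$.*

*Here $C$ also depends on $N$ and on a lower bound for the nonzero singular values of (1) for $j<N$.*

*Proof.* Write $q_j(x_f,\cdot)\in\mathcal B_j(f)$ for the part of $q$ that is homogeneous of degree $j$ in $x_\perp$. We first show that it lies in the range of (1).

Let $q=\operatorname{div}u$ with $u\in U_p$. Then $u_j(x_f,\cdot)\in\mathcal S_j(f)^n$ for all $j$, and
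$$q_j=\operatorname{div}_\perp u_{j+1}+\operatorname{div}_fu_j.$$
The first term is in the range. The second belongs to $\mathcal S_j(f)$. Every $g\in\mathcal S_j(f)$ is in the range, because $\operatorname{div}(x_\perp g)=(n-m+j)g$.

We now treat $j=0,\dots,N-1$ in turn. Suppose that $q$ already vanishes to order $j$ on $f$, and put $r=2N-j$. For $T\supset f$ and $|\alpha|=j$, apply Lemma 4 to $\partial_\perp^\alpha(q|_T)$, obtaining $\tilde c_{T,\alpha}$. Let $s_{T,\alpha}\in\mathcal S_{j+1}(f)^n$ be the image of $1_T\,x_\perp^\alpha/\alpha!$ under the pseudoinverse of (1). Put
$$v=\sum_{T,\alpha}\tilde c_{T,\alpha}\,s_{T,\alpha}\quad\text{on }\omega_f,\qquad v=0\quad\text{elsewhere}.$$

Then $v\in U_p$, and $\operatorname{div}v=q_j+O(|x_\perp|^{j+1})$. So $q-\operatorname{div}v$ vanishes to order $j+1$ on $f$.

The field $v$ vanishes to order $r+j+1=2N+1$ on $\partial f$, so the hypothesis on $\partial f$ persists. It vanishes to order $r\ge N+1$ on the facets not containing $f$, and hence on the other $m$-faces. Since $|x_\perp|\le C\rho_f$, Lemma 4 gives $|\nabla v|\le CM(1_{\omega_f}q)$.

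Replace $q$ by $q-\operatorname{div}v$ and continue. Let $v_f$ be the sum of the $N$ corrections. ∎

### 5.3 A single simplex

Let $T=\{x_i\ge0,\ \sum x_i\le1\}$, where in this subsection $x_1,\dots,x_n$ denote coordinates. Thus $\lambda_i=x_i$ for $i\ge1$. Write $b=b_T$, and let $U_p(T)$, $Q_p(T)$ be the spaces on the one-element mesh.

**Proposition 6.** *Suppose $q\in\mathbb P_{p-1}$ has mean zero on $T$ and vanishes on the $(n-2)$-faces. Then $q=\operatorname{div}v$ for some $v\in U_p(T)$ with $\|\nabla v\|\le C_n\|q\|$.*

We need three lemmas.

**Lemma 7.** *Every such $q$ belongs to $Q_p(T)$.*

*Proof.* Put $\ell=p-1-n$. The Bernstein basis gives $q=\sum_i(b/\lambda_i)q_i$ with $q_i\in\mathbb P_\ell$. In particular, $q=0$ if $\ell<0$.

Write $\sum q_i=\sum\lambda_ig_i$ with $g_i\in\mathbb P_{\ell-1}$. This is possible for $\ell\ge1$. For $\ell=0$, the mean condition gives $\sum q_i=0$, and we take $g_i=0$. There is then $w\in\mathbb P_\ell^n$ with $w\cdot\nabla\lambda_i=q_i-\lambda_ig_i$ for all $i$. It follows that $q-\operatorname{div}(bw)=bg$, where $g\in\mathbb P_{\ell-1}$ and $\int bg=0$.

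Let $e_{ij}$ be the edge vectors. The operator
$$\varphi\mapsto b^{-1}\operatorname{div}\Big(b\sum_{i<j}\lambda_i\lambda_j(e_{ij}\cdot\nabla\varphi)\,e_{ij}\Big)$$
maps $\mathbb P_{\ell-1}$ to itself and is symmetric in $L^2(b\,dx)$. Its kernel consists of the constants. So $g$ is in its range, and the field in parentheses lies in $U_p(T)$. ∎

**Lemma 8.** *If $q\in\mathbb P_\ell$ is divisible by $(x_1\cdots x_n)^2$, there is $Rq\in\mathbb P_{\ell+1}^n$ that vanishes on the facets $\{x_i=0\}$, $1\le i\le n$, and satisfies $\operatorname{div}Rq=q$ and $\|Rq\|_{H^1}\le C\|q\|$.*

*Proof.* Let $G=\int_0^{x_1}\!\cdots\int_0^{x_n}q$, and let $\pi(\chi)=3\chi^2-2\chi^3$. For $y\in\operatorname{supp}\theta$ and $s_i\in[0,1]$, put
$$z_i=(1-s_i)x_i+s_iy_i,\qquad\chi_i=\frac{(1-s_i)x_i}{z_i},\qquad F=G(z)\prod_i\pi(\chi_i).$$
Since $\prod z_i^3$ divides $G(z)$, the function $F$ is a polynomial. It has degree at most $\ell+n$ in $x$ and is divisible by $\prod x_i^2$. It equals $G(x)$ when all $s_i=0$, and it vanishes when all $s_i=1$. Define
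$$(Rq)_i=-\int_0^1\!\!\int\theta(y)\Big[\partial_{s_i}\prod_{l\ne i}\partial_{x_l}F\Big]_{s_1=\dots=s_n=s}dy\,ds .$$
The degree bound and the boundary values follow at once. The fundamental theorem of calculus in $s$ gives $\operatorname{div}Rq=\partial_1\cdots\partial_nG=q$.

For the bound, first work in one variable, with $G'=g$ and $\bar g(z)=G(z)/z$. Then
$$\partial_x[\pi(\chi)G(z)]=(1-s)\big[\pi(\chi)g(z)+(1-\chi)\pi'(\chi)\bar g(z)\big],$$
$$-\partial_s[\pi(\chi)G(z)]=(x-y)\pi(\chi)g(z)+\frac{y}{1-s}\,\chi\pi'(\chi)\bar g(z).$$
Apply these formulas in each variable. We have $\pi(1)=1$ and $\pi'(1)=0$, and the factor $(1-s)^{-1}$ cancels because $n\ge2$. With $P$ as in (3) for $k=n$, each component of $Rq-Pq$ is therefore a finite sum of terms
$$\int_0^1\!\!\int\theta(y)\,a(s,x,y)\,m(\chi)\,g(z)\,dy\,ds.\tag{12}$$
Here $a$ and $m$ are fixed polynomials with $m(1,\dots,1)=0$. The function $g$ is obtained from $q$ by taking Hardy averages in some of the variables, so $\|g\|_{L^2(T)}\le2^n\|q\|$.

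Since $z_i\ge c(x_i+s)$,
$$|m(\chi)|+|\nabla_y[m(\chi)]|\le\frac{Cs}{s+\delta(x)},\qquad|\nabla_x[m(\chi)]|\le\frac{C}{s+\delta(x)} .$$
Use $\nabla_x[g(z)]=\frac{1-s}{s}\nabla_y[g(z)]$ and integrate by parts in $y$. This bounds (12) and its gradient by $C\mathcal Hg(x)$. Lemma 1 and the $H^1$ bound for $P$ finish the proof. ∎

**Lemma 9.** *For $\ell\ge1$, every $q\in b^2\mathbb P_\ell$ can be written as $\sum_{i=0}^n\lambda_iq_i$ with $q_i\in b^2\mathbb P_{\ell-1}$ and $\|q_i\|\le C\|q\|$.*

*Proof.* Write $q=b^2g$ and work in $L^2(w\,dx)$ with $w=b^4$. Let $\mathcal V_\ell=\mathbb P_\ell\ominus\mathbb P_{\ell-1}$. Elements of $\mathbb P_{\ell-1}$ are handled by $\sum\lambda_i=1$, so we may assume $g\in\mathcal V_\ell$.

Let $X$ be the Euler field about vertex $j$. Then $X\cdot\nabla g-\ell g\in\mathbb P_{\ell-1}$ and $X\cdot\nabla w=4(n+1-1/\lambda_j)w$. So the identity $\int\operatorname{div}(Xg^2w)=0$ becomes
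$$4\int g^2\frac{w}{\lambda_j}=(5n+4+2\ell)\int g^2w.$$
For $\varphi\in\mathcal V_{\ell-1}$, integration by parts and this identity, applied to $g$ and to $\varphi$, give
$$|(\partial_ig,\varphi)_w|=4\Big|\int g\varphi\Big(\frac1{\lambda_i}-\frac1{\lambda_0}\Big)w\Big|\le C\ell\,\|g\|_w\|\varphi\|_w .$$
Thus the orthogonal projection $g_i$ of $\partial_ig/\ell$ onto $\mathcal V_{\ell-1}$ satisfies $\|g_i\|_w\le C\|g\|_w$. By Euler's identity, the remainder $g-\sum_{i\ge1}x_ig_i$ lies in $\mathbb P_{\ell-1}$, and its norm is at most $C\|g\|_w$. ∎

*Proof of Proposition 6.* By Lemma 7, it suffices to bound a preimage of each $q\in Q_p(T)$. By finite dimensionality, it suffices to treat large $p$.

Apply Lemma 5 on the one-element mesh for $m=0,\dots,n-1$, with $N=2^{n-m}$. After subtracting the divergence of a uniformly bounded field, we may assume that $b^2$ divides $q$. Write $q=\sum\lambda_iq_i$ by Lemma 9. Let $R_i$ be the operator of Lemma 8 with vertex $i$ as origin. Then
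$$v=\sum_i\lambda_iR_iq_i\in U_p(T),\qquad e:=q-\operatorname{div}v=-\sum_i\nabla\lambda_i\cdot R_iq_i ,$$
and $\|\nabla v\|+\|e\|_{H^1}\le C\|q\|$. Also, $e$ has mean zero.

Let $\mathcal R:L_0^2(T)\to H_0^1(T)^n$ be a bounded right inverse of the divergence. By Rellich's theorem, it maps $H^1$-bounded sets to precompact sets. The union of the spaces $U_p(T)$ is dense in $H_0^1(T)^n$. Hence the $H_0^1$-orthogonal projection $v'$ of $\mathcal Re$ onto $U_p(T)$ satisfies
$$\|\nabla v'\|\le C\|e\|,\qquad\|e-\operatorname{div}v'\|\le\varepsilon_p\|e\|_{H^1},$$
where $\varepsilon_p\to0$ is independent of $e$.

So for large $p$, every $q\in Q_p(T)$ has an approximate preimage in $U_p(T)$ of norm at most $C\|q\|$, with residual at most $\|q\|/2$. The residual again lies in $Q_p(T)$. Iterate and sum the geometric series. ∎

By the Piola transform, Proposition 6 holds on every element, with a constant depending only on $n$ and the shape regularity.

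### 5.4 The whole mesh

For $w\in H_0^1(\Omega)^n$, define the flux interpolant
$$\mathcal Fw=\sum_{F\text{ interior facet}}\frac{\int_Fw\cdot n_F}{\int_Fb_F^2}\,b_F^2\,n_F\in U_{2n}.$$
Then $\operatorname{div}(w-\mathcal Fw)$ has mean zero on every element, and $\operatorname{div}\mathcal Fw$ vanishes on all $(n-2)$-faces. The trace inequality gives
$$\|\nabla\mathcal Fw\|^2\le C\sum_T\big(h_T^{-2}\|w\|_{L^2(T)}^2+\|\nabla w\|_{L^2(T)}^2\big).$$

Let $p\ge p_0$ and $q\in Q_p$. We subtract divergences of fields in $U_p$ in four steps.

1. Choose $u\in H_0^1(\Omega)^n$ with $\operatorname{div}u=q$ and $\|\nabla u\|\le C_\Omega\|q\|$. Let $u_1\in U_1$ be its Scott–Zhang interpolant. Subtracting the divergence of $u_1+\mathcal F(u-u_1)$ makes all element means zero.
2. For $m=0,\dots,n-2$ in turn, apply Lemma 5 to all $m$-faces with $N=2^{n-2-m}$. The case $m=0$ is allowed because $p\ge2^{n-1}+1$, and each stage provides the hypothesis of the next. The remainder now vanishes on all $(n-2)$-faces.
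3. Once Step 2 is complete, replace each correction $v_f$ by $v_f-\mathcal Fv_f$. This restores zero element means and preserves vanishing on the $(n-2)$-faces. On each element, $v_f$ vanishes on some facet, so Poincaré's inequality gives $\|\nabla\mathcal Fv_f\|\le C\|\nabla v_f\|$.
4. Remove the remainder element by element, using Proposition 6.

The patches have bounded overlap, so each step is bounded with a constant of the stated type. This proves part 2 of Theorem B. On a fixed mesh $\Theta>0$, and $\beta_p>0$ for each of the finitely many $p<p_0$. This proves part 1. ∎

*Proof of Corollary C.* On the barycentric split of a reference simplex, $Q_p$ is the space of all mean-zero piecewise polynomials of degree at most $p-1$ [GN]. Part 1 of Theorem B bounds preimages there uniformly in $p$. On the refinement of a shape-regular mesh, first remove the means over the unsplit elements as in Step 1, using $b_F$ in place of $b_F^2$. This requires only $p\ge n$. Then apply the reference result on each unsplit element through the Piola transform.

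Freudenthal meshes have finitely many local configurations up to scaling, so $\Theta$ is uniformly positive. Part 2 of Theorem B covers $p\ge6$. For each of $p=4,5$, uniformity in the mesh size is the main theorem of [DMYZ] and of [LL]. ∎
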